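\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mf}{\mathfrak}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\PW}{\mathrm{PW}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Khat}{\widehat{K}}
\newcommand{\ec}{e_{\mathrm{c}}}
\newcommand{\enc}{e_{\mathrm{nc}}}

\numberwithin{equation}{section}
\theoremstyle{plain}
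\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\title{The trace Paley--Wiener theorem for covering groups\\ through the Mackey analogy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the trace Paley--Wiener theorem for $K$-finite test functions on every real reductive group in Harish-Chandra's class, with sharp control of supports. For nonlinear covering groups this is the hypothesis under which W.-W.~Li established the invariant trace formula, which therefore holds unconditionally. We compare traces on the group with traces on its Cartan motion group. The comparison is triangular for the height of $K$-types, as in the work of Afgoustidis and Clare on stratified equivalence. On the motion group the problem becomes a restriction theorem in invariant theory, which we prove using a Lefschetz formula.
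\end{abstract}

\section*{Introduction}

Let $G$ be a real reductive group with maximal compact subgroup $K$. A $K$-finite test function $f$ on $G$ determines a function $\pi\mapsto\tr\pi(f)$ on the tempered dual, and the trace Paley--Wiener problem is to describe the functions so obtained. For the real points of a connected reductive algebraic group it was solved by Clozel and Delorme \cite{CD84,CD90}. Their theorem, with its $p$-adic counterpart \cite{BDK}, is one of the foundations of Arthur's invariant trace formula \cite{Art88}.

Here we solve the problem for all groups in Harish-Chandra's class, linear or not. We first recall why the nonlinear case is needed, and then the ideas from the Mackey analogy that we bring to it.

\paragraph*{Covering groups.} In a series of papers ending with \cite{Li14}, Li extended the trace formula to finite central covers of adelic reductive groups. His invariant trace formula rests on one hypothesis \cite[\S\,3.3]{Li14}: the $K$-finite trace Paley--Wiener theorem should hold, at the real places, for every Levi subgroup of the cover. He verified it in special cases, notably the metaplectic covers of $\mathrm{GL}(n)$ and the double cover of $\mathrm{Sp}(2n)$, and left the general case open. The same restriction appears in his later work \cite[\S\,2.8]{Li21}. The other versions of the theorem known to us do not fill this gap. Those of Bouaziz \cite{Bou} and Li \cite{Li12} concern larger spaces of test functions, and that of Delorme and Mezo \cite{DM} concerns twisted traces on linear groups.

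The difficulty is that the method of Clozel and Delorme uses the multiplicity one property of lowest $K$-types. As Li points out in \cite{Li12}, that property depends on the group being algebraic or connected. It does fail for covers: Example~\ref{ex-mult} exhibits a principal series whose lowest $K$-type occurs twice.

\paragraph*{The Mackey analogy and its triangular form.} Write $\mf g=\mf k\oplus\mf p$, and let $G_0=K\ltimes\mf p$ be the Cartan motion group. For linear groups, the Mackey bijection \cite{Hig,Afg} matches a tempered representation $\pi_{L,\tau,\nu}$ of $G$ with a representation $\varrho_{L,\mu,\nu}$ of $G_0$. Here $\tau$ is a \emph{tempiric} representation of a Levi factor (irreducible, tempered, with real infinitesimal character), and $\mu$ is the lowest $K$-type of $\tau$; see \cite{BHY}. Clare, Higson and Rom\'an \cite{CHR} constructed an embedding of $\mathrm C^*$-algebras along which $\pi_{L,\tau,\nu}$ pulls back to a representation $\varrho_{L,\tau,\nu}$ of $G_0$. Afgoustidis and Clare \cite{AC} proved that this embedding is a stratified equivalence. Their argument rests on the decomposition
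\[
\varrho_{L,\tau,\nu}=\varrho_{L,\mu,\nu}\oplus(\text{terms of greater height}).
\]
Once both sides are filtered by the height of $K$-types, the extra terms disappear from the subquotients.

We apply this idea to traces. The embedding is replaced by the symmetrization map $S(\mf p_\C)\to U(\mf g_\C)$, under which $\pi_{L,\tau,\nu}$ becomes $\varrho_{L,\tau,\nu}$ to leading order in $\nu$. Triangularity is needed only for the tempiric representations of Levi factors, and for these multiplicity one remains true on covers.

\paragraph*{Our results.} Let $\cH_r(G)$ be the space of $K$-finite smooth functions supported in the ball of radius $r$ around $K$. Let $\cI_r(G)$ be the space of functions on the tempered dual which are supported on the representations meeting some finite set of $K$-types, and which are Paley--Wiener functions of type $r$ along every parabolically induced family. The main result is the following (see Theorem~\ref{th-main}).

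\begin{theorema}
For every group $G$ in Harish-Chandra's class and every $r>0$, the trace map $\cH_r(G)\to\cI_r(G)$ is surjective. It has a continuous linear right inverse on the subspace attached to each finite set of $K$-types.
\end{theorema}

Consequently Li's hypothesis always holds, and so does the invariant trace formula for covering groups (Corollary~\ref{cor-covers}). We deduce Theorem~A from an algebraic statement, in which test functions are replaced by distributions supported on $K$ and Paley--Wiener functions by polynomials (see Theorem~\ref{th-motion}, Proposition~\ref{prop-mackey} and Theorem~\ref{th-algebraic}).

\begin{theoremb}
For both $G$ and $G_0$, the traces of the $K$-finite distributions supported on $K$ are exactly the families of polynomials that are compatible with conjugation and with induction in stages. The two graded spaces of such families are canonically isomorphic.
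\end{theoremb}

For $G_0$ this is a Chevalley restriction theorem for the pairs $(k,\xi)\in K\times\mf p$ in which $k$ fixes $\xi$. It is a relative of the theorems of Joseph \cite{Jos} and Tevelev \cite{Tev} on functions of two variables in $\mf g$ or in $\mf p$. We prove it by taking traces of endomorphisms of complexes built from $\theta$-stable parabolic subalgebras. This imitates the reduction to split groups by cohomological induction in \cite{Vog79,Del84}. The passage from polynomials to Paley--Wiener functions uses Arthur's theorem \cite{Art83} and results of Cowling and Ra\"is, a device taken from Clozel and Delorme. An algebraic form of the Mackey deformation has also been studied by Gaudillot-Estrada \cite{GE}, with applications to primitive spectra and periodic cyclic homology.

\paragraph*{Organization of the paper.} Section~\ref{sec-prelim} gathers what we need about tempered representations and states the main theorem. Section~\ref{sec-motion} treats the motion group, and uses no representation theory of $G$. Section~\ref{sec-mackey} compares the two groups and completes the proof of Theorem~B. Section~\ref{sec-pw} proves Theorem~A and applies it to covers.

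\section{The tempered dual and the Paley--Wiener space}\label{sec-prelim}

\subsection{Parameters for the tempered dual}

Throughout, $G$ is in Harish-Chandra's class \cite[\S\,3]{HC75}. This means that $\mf g$ is reductive, $G$ has finitely many components, $\Ad(G)\subset\operatorname{Int}(\mf g_\C)$, and the connected subgroup with Lie algebra $[\mf g,\mf g]$ has finite center. Every finite central extension of the group of real points of a connected reductive algebraic group is in this class.

Fix a Cartan involution $\theta$, with $K=G^\theta$ and $\mf g=\mf k\oplus\mf p$. Fix an invariant form on $\mf g$ for which $\mf k\perp\mf p$, and which is negative definite on $\mf k$ and positive definite on $\mf p$. We use it to identify subspaces of $\mf p_\C$ with their duals, and $S(\mf p_\C)$ with the algebra $\C[\mf p]$ of polynomial functions. We write $k\xi$ for $\Ad(k)\xi$. Compact groups carry Haar measures of mass one, and $\cO(K)$ denotes the span of the matrix coefficients of finite-dimensional representations of $K$.

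By a \emph{Levi subgroup} we mean the centralizer $L$ in $G$ of an abelian subspace of $\mf p$. Let $\mf a_L$ be the intersection of $\mf p$ with the center of $\mf l$. Then $L=Z_G(\mf a_L)=M_L\times\exp\mf a_L$, and both $L$ and $M_L$ are in Harish-Chandra's class. We put
\[
K_L=K\cap L,\qquad W_L=N_K(\mf a_L)/K_L,\qquad d(L)=\dim\mf a_L .
\]
There are finitely many $K$-conjugacy classes of Levi subgroups, and $L'\subsetneq L$ implies $\mf a_{L'}\supsetneq\mf a_L$.

Let $\Pi(L)$ be the set of classes of tempiric representations of $M_L$. It contains the discrete series. For $\tau\in\Pi(L)$ and $\nu\in\mf a_{L,\C}$, set
\[
\pi_{L,\tau,\nu}=\Ind_{LN}^G(\tau\otimes e^{\nu}\otimes1),
\]
where $LN$ is a parabolic subgroup with Levi factor $L$ and the induction is normalized. The restriction of $\pi_{L,\tau,\nu}$ to $K$ is $\Ind_{K_L}^K\tau$. For $\nu\in i\mf a_L$ it is a finite sum of irreducible tempered representations, and its class depends only on the $K$-conjugacy class of $(L,\tau,\nu)$.

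If $L'\subset L$ and $\tau'\in\Pi(L')$, let $i_{L'}^L\tau'$ be the representation of $M_L$ parabolically induced from $\tau'$ with continuous parameter zero. It is a finite sum of elements $\tau_j$ of $\Pi(L)$, all with the same infinitesimal character. Induction in stages gives
\begin{equation}\label{eq-stages}
\pi_{L',\tau',\nu}\simeq\bigoplus\nolimits_j\pi_{L,\tau_j,\nu}\qquad(\nu\in i\mf a_L).
\end{equation}

\begin{lemma}\label{lem-tempered}
Every irreducible tempered representation of $G$ is equivalent to some $\pi_{L,\tau,\nu}$ with $\nu\in i\mf a_L$.
\end{lemma}

\begin{proof}
Such a representation is a summand of some $\pi_{L',\delta,\nu}$, with $\delta$ in the discrete series and $\nu\in i\mf a_{L'}$. Put $L=Z_G(\nu)$, and induce from a parabolic subgroup contained in one with Levi factor $L$. By Harish-Chandra's commuting algebra theorem \cite[Theorem~38.1]{HC76}, the commutant of $\pi_{L',\delta,\nu}$ is spanned by the normalized intertwining operators of the elements of $W_{L'}$ that fix $\delta$ and $\nu$. These elements are represented in $K_L$, so their operators are induced from endomorphisms of $i_{L'}^L\delta$. Hence the summands in \eqref{eq-stages}, for $\tau'=\delta$, are irreducible.
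\end{proof}

\subsection{Lowest $K$-types}

The \emph{height} of a $K$-type is $\|\lambda+2\rho_K\|$, where $\lambda$ is a highest weight of its restriction to $K^0$. Only finitely many $K$-types have height below a given bound. The \emph{lowest $K$-types} of a representation are its $K$-types of least height. We need Vogan's theory only for connected groups, in the following form.

\begin{theorem}[Vogan]\label{th-vogan}
Suppose $G$ is connected. For $\delta$ in the discrete series of $M_L$, let $A(L,\delta)$ be the set of lowest $K$-types of $\pi_{L,\delta,0}$.
\begin{enumerate}[(a)]
\item The elements of $A(L,\delta)$ have multiplicity one in $\pi_{L,\delta,0}$.
\item If $A(L,\delta)$ meets $A(L',\delta')$, then $(L,\delta)$ and $(L',\delta')$ are $K$-conjugate.
\item Every irreducible summand of $\pi_{L,\delta,0}$ contains an element of $A(L,\delta)$.
\end{enumerate}
\end{theorem}

See \cite{Vog79}, which treats connected semisimple groups with finite center without assuming linearity, and also \cite{Del84,CD84}. A connected reductive group is a finite central quotient of the product of such a group with an abelian group, so the reductive case follows.

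For linear groups the next statement is \cite[Theorem~1.2]{Vog07}. We do not claim it as new in general, but we include a deduction from Theorem~\ref{th-vogan} because we need it for groups that are neither linear nor connected.

\begin{proposition}\label{prop-tempiric}
Every tempiric representation of $G$ has exactly one lowest $K$-type, which has multiplicity one. This defines a bijection from the set of classes of tempiric representations onto $\Khat$.
\end{proposition}

\begin{proof}
Suppose first that $G$ is connected. A tempiric representation is a summand of some $\pi_{L,\delta,0}$. By Theorem~\ref{th-vogan} its lowest $K$-types have multiplicity one, and inequivalent tempiric representations have disjoint sets of lowest $K$-types. Let $n_R$ be the number of $K$-types of height at most $R$, and let $t_R$ be the number of tempiric representations containing one of them. Then $t_R\le n_R$, and it suffices to prove $t_R\geq n_R$ for all $R$. This follows by linear algebra once we know that each $\mu\in\Khat$ is a finite linear combination of the $K$-characters of tempiric representations.

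To see this we use Zuckerman's inversion of the Blattner formula (compare \cite{Vog07}). Let $T$ be a maximal torus of $K$, and let $\mf n$ be the nilradical of the $\theta$-stable Borel subalgebra defined by a regular element of $i\mf t$. For a character $\lambda$ of $T$, let $\chi(\lambda)$ be the virtual representation of $K$ given by Weyl's formula for the positive roots in $\mf n\cap\mf k_\C$, and extend $\chi$ additively. By Blattner's formula for cohomological induction \cite[Chapter~V]{KV}, the locally finite sum
\[
B(\lambda)=\sum_{m\ge0}\chi\big(\lambda\otimes S^m(\mf n\cap\mf p_\C)\big)
\]
is the $K$-character of a virtual $(\mf g,K)$-module of finite length. If $\lambda$ is the highest weight of $\mu$, the Koszul identity gives $\mu=\sum_j(-1)^jB(\lambda\otimes\Lambda^j(\mf n\cap\mf p_\C))$. By the Langlands classification and Lemma~\ref{lem-tempered}, every module of finite length has the $K$-character of a finite combination of representations $\pi_{L,\tau,0}$. These are finite sums of tempiric representations, as required.

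For general $G$, the tempiric representations are the irreducible summands of the representations $X=\Ind_{G^0}^G\tau_0$, with $\tau_0$ tempiric for $G^0$. Let $\mu_0$ be the lowest $K^0$-type of $\tau_0$. The sum of the $K$-types of least height in $X$ is $E=\Ind_{K^0}^K\mu_0$, and it generates $X$. So restriction is an injective algebra homomorphism $\End_G(X)\to\End_K(E)$. The dimensions of these algebras are the orders of the stabilizers of $\tau_0$ and of $\mu_0$ in $K/K^0=G/G^0$, which are equal by the connected case. Thus restriction is an isomorphism. It follows that each irreducible summand of $X$ meets $E$ in an irreducible $K$-module, and that this matches the classes of summands of $X$ with those of $E$. Letting $\tau_0$ vary up to $K$-conjugacy gives the result.
\end{proof}

Multiplicity one does not extend to the rest of the tempered dual.

\begin{example}\label{ex-mult}
Let $G$ be the double cover of $\mathrm{GL}(2,\R)\times\mathrm{GL}(2,\R)$ defined by the cocycle $(g,g')\mapsto(\det g_1,\det g_2')_\R$, where $(\cdot,\cdot)_\R$ is the Hilbert symbol. For the diagonal Levi subgroup $L$, the group $M_L$ has order $32$. Its center has index $4$, and is generated by the kernel of the cover and the matrices $-1$ of the two factors. There is one irreducible representation $\sigma$ of $M_L$ in which these three generators act by $-1$, and it has dimension $2$. There is one genuine $K$-type $\mu$ with weights $(\pm1,\pm1)$, and it has dimension $4$. Hence $\mu|_{M_L}=2\sigma$, and $\mu$ is the lowest $K$-type of $\pi_{L,\sigma,\nu}$, with multiplicity two.
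\end{example}

\subsection{The Paley--Wiener space}

Fix $r>0$. For a Euclidean space $\mf a$, let $\PW_r(\mf a)$ be the Fr\'echet space of entire functions $u$ on $\mf a_\C$ such that
\[
\sup_\nu\,(1+\|\nu\|)^ne^{-r\|\operatorname{Re}\nu\|}|u(\nu)|<\infty\quad\text{for all }n .
\]
These are the Fourier--Laplace transforms of the smooth functions supported in the closed ball of radius $r$.

For a finite set $\Gamma\subset\Khat$, let $e_\Gamma\in\cO(K)$ be the corresponding idempotent. Let $\cH_r(G)_\Gamma$ be the Fr\'echet space of smooth functions $f=e_\Gamma*f*e_\Gamma$ supported in $K\exp\{X\in\mf p:\|X\|\le r\}$, and let $\cH_r(G)$ be the union of these spaces.

\begin{definition}\label{def-pw}
Let $\cI_r(G)_\Gamma$ be the space of functions $\varphi$ on the tempered dual, extended additively to finite direct sums, such that:
\begin{enumerate}[(i)]
\item $\varphi(\pi)=0$ unless $\pi$ contains a $K$-type in $\Gamma$;
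\item for every $L$ and every $\tau\in\Pi(L)$, the function $\nu\mapsto\varphi(\pi_{L,\tau,\nu})$ on $i\mf a_L$ extends to an element of $\PW_r(\mf a_L)$.
\end{enumerate}
Let $\cI_r(G)$ be the union of these spaces.
\end{definition}

By (i), Frobenius reciprocity and Proposition~\ref{prop-tempiric}, only finitely many conjugacy classes of pairs $(L,\tau)$ give a nonzero function in (ii). These functions determine $\varphi$ by Lemma~\ref{lem-tempered}, and they define the topology of $\cI_r(G)_\Gamma$. The same lemma, applied to $M_L$, shows that (ii) then holds for all irreducible tempered representations of $M_L$, as in the usual formulation.

The trace map sends $\cH_r(G)_\Gamma$ continuously into $\cI_r(G)_\Gamma$. This is the easy direction: $\tr\pi_{L,\tau,\nu}(f)$ is the Fourier--Laplace transform of a smooth function on $\mf a_L$, obtained from the constant term of $f$ along $LN$ and supported in the ball of radius $r$. Our goal is the converse.

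\begin{theorem}\label{th-main}
For every finite set $\Gamma\subset\Khat$ there is a finite set $\Gamma'\subset\Khat$ with the following property. For each $r>0$ there is a continuous linear map $\varphi\mapsto f_\varphi$ from $\cI_r(G)_\Gamma$ to $\cH_r(G)_{\Gamma'}$ such that $\tr\pi(f_\varphi)=\varphi(\pi)$ for every irreducible tempered $\pi$.
\end{theorem}

It will be convenient to work with families indexed by Levi subgroups. Let $C(L)$ be the space of finitely supported functions on $\Pi(L)$, extended additively to finite sums.

\begin{definition}
Let $\cP$, resp.\ $\cP_r$, be the space of families $(\varphi_L)$, with $\varphi_L$ in $C(L)\otimes\C[\mf a_L]$, resp.\ in $C(L)\otimes\PW_r(\mf a_L)$, such that
\begin{align}
\varphi_{kLk^{-1}}(k\tau,k\nu)&=\varphi_L(\tau,\nu)&&(k\in K),\label{eq-C1}\\
\varphi_{L'}(\tau',\nu)&=\varphi_L(i_{L'}^L\tau',\nu)&&(L'\subset L,\ \nu\in\mf a_{L,\C}).\label{eq-C2}
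\end{align}
An element $c$ of $C(L)$ is \emph{cuspidal} if $c(i_{L'}^L\tau')=0$ for all $L'\subsetneq L$ and $\tau'\in\Pi(L')$. We write $C_{\mathrm{cusp}}(L)$ for the space of these elements.
\end{definition}

By \eqref{eq-stages}, the formula $\varphi_L(\tau,\nu)=\varphi(\pi_{L,\tau,\nu})$ embeds $\cI_r(G)$ into $\cP_r$. The space $\cP$ is graded by the degree in $\nu$.

\section{Traces on the Cartan motion group}\label{sec-motion}

\subsection{A restriction theorem}

Let $\cA$ be the space of functions $F\in\cO(K)\otimes\C[\mf p]$ such that $F(gkg^{-1},g\xi)=F(k,\xi)$ for all $g\in K$. Let $F_L$ denote the restriction of $F$ to $K_L\times\mf a_L$.

Elements of $\cO(K)\otimes\C[\mf p]$ may be viewed as $K$-finite distributions on $G_0$ supported on $K$, and averaging over $K$ does not change their traces. For a representation $\mu$ of $K_L$, put $\varrho_{L,\mu,\nu}=\Ind_{K_L\ltimes\mf p}^{G_0}(\mu\otimes e^\nu)$. The trace of $F\in\cA$ in this representation is $\tr\mu(F_L(\cdot,\nu))$, as computed in \eqref{eq-trace-motion} below. So the family $(F_L)$ records the traces of $F$.

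\begin{definition}
Let $\cP^0$ be the space of families $(\phi_L)$, with $\phi_L\in\cO(K_L)\otimes\C[\mf a_L]$, which are invariant under $K$-conjugation and satisfy $\phi_{L'}=\phi_L$ on $K_{L'}\times\mf a_L$ whenever $L'\subset L$.
\end{definition}

\begin{theorem}\label{th-motion}
The map $F\mapsto(F_L)$ from $\cA$ to $\cP^0$ is surjective.
\end{theorem}

The theorem is a consequence of the following statement about one Levi subgroup at a time.

\begin{proposition}\label{prop-extension}
Let $\psi\in\cO(K_L)\otimes\C[\mf a_L]$ be invariant under $N_K(\mf a_L)$, and suppose it vanishes on $K_{L'}\times\mf a_L$ for every $L'\subsetneq L$. There exists $F\in\cA$ such that $F_L=\psi$, and $F_{L'}=0$ for every $L'$ with $d(L')\geq d(L)$ that is not conjugate to $L$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th-motion}, given Proposition~\ref{prop-extension}]
Suppose $\phi\in\cP^0$ satisfies $\phi_L=0$ for $d(L)>d$. If $d(L)=d$, then $\phi_L$ satisfies the hypotheses of the proposition. Subtract from $\phi$ the families of the resulting functions $F$, one for each conjugacy class of such $L$. The difference vanishes for $d(L)>d-1$, and we conclude by induction on $d$.
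\end{proof}

\subsection{A Lefschetz formula}

We write $\str$ for the alternating sum of traces on cohomology.

\begin{lemma}\label{lem-lefschetz}
Let $t$ generate a finite cyclic group acting on a smooth complex projective variety $Y$. Let $\cF$ be an object of the bounded derived category of equivariant coherent sheaves, and let $a$ be an endomorphism of $\cF$. Let $\Phi$ be the set of fixed points of $t$ in the support of the cohomology of $\cF$. If $t$ fixes no nonzero vector of $T_y^*Y$ for any $y\in\Phi$, then
\[
\str\big(ta\,;R\Gamma(Y,\cF)\big)=\sum_{y\in\Phi}\frac{\str\big(ta\,;\cF\otimes^{\mathbf L}\C_y\big)}{\det(1-t\,;T_y^*Y)} .
\]
\end{lemma}

\begin{proof}
The points of $\Phi$ are isolated fixed points, so the sum is finite. Both sides are additive under truncation, so we may assume that $\cF$ is a sheaf. As $\End(\cF)$ is finite-dimensional, $\cF$ is the direct sum of the generalized eigensheaves of $a$. A nilpotent endomorphism commuting with $t$ contributes zero to both sides. We may therefore assume $a=1$. This case is the Lefschetz formula for equivariant coherent sheaves \cite{Don,BFQ}, \cite[\S\,5.11]{CG}, in which the fixed components that miss the support of $\cF$ contribute nothing.
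\end{proof}

\subsection{Proof of the extension property}

We now prove Proposition~\ref{prop-extension}.

\subsubsection{Reduction to Cartan subgroups}

For a $\theta$-stable Cartan subalgebra $\mf h_1=\mf t_1\oplus\mf a_1$ of $\mf g$, put $T_1=Z_K(\mf h_1)$. This group may be disconnected and nonabelian, but $T_1^0=\exp\mf t_1$ is central in it. An element $t\in T_1$ acts on each root space $\mf g_\alpha$ by a scalar $t^\alpha$. The Levi subgroup $L_1=Z_G(\mf a_1)$ satisfies $\mf a_{L_1}=\mf a_1$ and $T_1\subset K_{L_1}$.

For any Levi subgroup $L'$, each $k\in K_{L'}$ lies in some $T_1$ with $\mf a_1\supset\mf a_{L'}$. Indeed $\Ad(k)$ is a semisimple inner automorphism of $\mf l'_\C$. Its fixed subalgebra in $\mf l'$ is therefore $\theta$-stable, reductive and of full rank, and we take for $\mf h_1$ one of its $\theta$-stable Cartan subalgebras.

Apply this to $k\in K_L$. If $\mf a_1\neq\mf a_L$, then $L_1\subsetneq L$, so $\psi(k,\cdot)=0$. If this happens for every $k$, take $F=0$. Otherwise there is a $\theta$-stable Cartan subalgebra $\mf h=\mf t\oplus\mf a$ with $\mf a=\mf a_L$. It is unique up to $K_L$-conjugacy, since $\mf t$ is a Cartan subalgebra of $\mf k\cap\mf l$. Put $T=Z_K(\mf h)$. By the previous paragraph, it suffices to find $F\in\cA$ such that
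\begin{equation}\label{eq-goal}
\begin{aligned}
F&=\psi&&\text{on }T\times\mf a,\\
F&=0&&\text{on }T_1\times\mf a_1\text{ if }\dim\mf a_1\geq\dim\mf a\text{ and }\mf h_1\text{ is not $K$-conjugate to }\mf h.
\end{aligned}
\end{equation}

\subsubsection{Division by the noncompact denominator}

Put $J=Z_G(\mf t)$, $K_J=K\cap J$ and $\mf p_J=\mf p\cap\mf j$. The roots of $\mf h$ in $\mf j_\C$ are the real roots, and $\mf a$ is maximal abelian in $\mf p_J$. Choose $x\in i\mf t$ on which no nonreal root vanishes. Let $\mf u$ be the sum of the positive eigenspaces of $\operatorname{ad}x$, and put $\mf q=\mf j_\C\oplus\mf u$. This is a $\theta$-stable parabolic subalgebra, and $K_J$ normalizes $\mf u$.

For $t\in T$, let $\ec(t)$, resp.\ $\enc(t)$, be the product of the factors $1-t^\beta$ over the compact, resp.\ noncompact, imaginary roots $\beta$ in $\mf u$. A pair $\{\alpha,\theta\alpha\}$ of complex roots in $\mf u$ contributes one line to $\mf u\cap\mf k_\C$ and one to $\mf u\cap\mf p_\C$, and $t$ acts on both by $t^\alpha$. So, wherever the denominator on the left is nonzero,
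\begin{equation}\label{eq-ratio}
\frac{\det(1-t\,;\mf u\cap\mf p_\C)}{\det(1-t\,;\mf u\cap\mf k_\C)}=\frac{\enc(t)}{\ec(t)} .
\end{equation}

\begin{lemma}
The restriction of $\psi$ to $T\times\mf a$ is divisible by $\enc$ in $\cO(T)\otimes\C[\mf a]$.
\end{lemma}

\begin{proof}
Suppose $t^\beta=1$ for a noncompact imaginary root $\beta$. Then $t$ fixes a nonzero vector $X\in\mf p\cap(\mf g_\beta+\mf g_{-\beta})$, which commutes with $\mf a$. So $t\in K_{L'}$ for $L'=Z_G(\mf a+\R X)\subsetneq L$, and $\psi(t,\cdot)=0$.

On a component $t_0T^0$, the elements of $\cO(T)$ are the Laurent polynomials in $z\in T^0$. If $\beta$ is $n$ times a primitive character $\beta_0$ of $T^0$, then $1-t_0^\beta z^\beta$ is a product of $n$ distinct prime factors $1-\zeta z^{\beta_0}$, with $|\zeta|=1$. A Laurent polynomial that vanishes on the zero set in $T^0$ of such a factor is divisible by it. Distinct imaginary roots in $\mf u$ are not proportional on $\mf t$, so the prime factors of $\enc$ are pairwise nonassociate. The lemma follows.
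\end{proof}

Put $\mathsf N=N_K(\mf h)$ and $\mathsf N_J=\mathsf N\cap K_J$. The function $\psi$ is $\mathsf N$-invariant on $T\times\mf a$, while $\ec$ and $\enc$ are $\mathsf N_J$-invariant. Therefore
\begin{equation}\label{eq-psi0}
\psi_0=\frac{1}{[\mathsf N:\mathsf N_J]}\,\frac{\ec}{\enc}\,\psi
\end{equation}
is an $\mathsf N_J$-invariant element of $\cO(T)\otimes\C[\mf a]$.

\subsubsection{Extension inside $J$}

\begin{lemma}\label{lem-split}
There are a finite-dimensional representation $V$ of $K_J$ and a $K_J$-equivariant polynomial map $a\colon\mf p_J\to\End(V)$ such that $\psi_0(t,\xi)=\tr(t\,a(\xi)\,;V)$ on $T\times\mf a$.
\end{lemma}

\begin{proof}
By the Peter--Weyl theorem, it is enough to extend $\psi_0$ to a $K_J$-invariant element of $\cO(K_J)\otimes\C[\mf p_J]$. The torus $T^0$ is central in $J$. Decomposing $\psi_0$, we may assume that $\psi_0(zt,\xi)=\chi(z)\psi_0(t,\xi)$ for a character $\chi$ of $T^0$.

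For $t\in T$, let $K_t$ be the identity component of the centralizer of $t$ in $K_J$. The fixed subalgebra $\mf j^t$ is reductive and $\theta$-stable, and $\mf a$ is maximal abelian in $\mf p_J^t$. The normalizer of $\mf a$ in $K_t$ lies in $\mathsf N_J$ and fixes $t$, so it fixes $\psi_0(t,\cdot)$. By Chevalley's theorem, $\psi_0(t,\cdot)$ extends uniquely to a $K_t$-invariant polynomial $p_t$ on $\mf p_J^t$, of the same degree. We extend $p_t$ to $\mf p_J$ by orthogonal projection. By uniqueness, $p_{zt}=\chi(z)p_t$ for $z\in T^0$.

Suppose $g\in K_J$ and $t'=gtg^{-1}\in T$. We claim that $p_{t'}(g\xi)=p_t(\xi)$. Both $g\mf a$ and $\mf a$ are maximal abelian in $\mf p_J^{t'}$. After multiplying $g$ on the left by an element of $K_{t'}$, we may thus assume $g\in\mathsf N_J$. The claim then follows from the invariance of $\psi_0$ and uniqueness.

Let $O$ be the union of the $K_J$-conjugates of $T$. By the claim, the formula $\psi_1(gtg^{-1},g\xi)=p_t(\xi)$ defines a $K_J$-invariant function on $O\times\mf p_J$ that extends $\psi_0$. The set $O$ is a finite union of orbits of the compact group $H=T^0\times K_J$, acting by translation and conjugation. As a polynomial in $\xi$ the function $\psi_1$ has bounded degree, and its equivariance shows that its coefficients are $H$-finite continuous functions on $O$.

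The restriction map $\cO(K_J)\to C(O)$ is $H$-equivariant with dense image, and the $H$-isotypic subspaces of $C(O)$ are finite-dimensional. So its image contains every $H$-finite function. Extend the coefficients of $\psi_1$ to $K_J$, and average over $K_J$.
\end{proof}

\subsubsection{Construction of $F$}

Let $\mathbf K$ and $\mathbf K_J$ be the complexifications of $K$ and $K_J$, and put $\mathbf Q=\mathbf K_J\ltimes\exp(\mf u\cap\mf k_\C)$. The Lie algebra of $\mathbf Q$ is parabolic in $\mf k_\C$, so
\[
Y=\mathbf K/\mathbf Q=K/K_J
\]
is a smooth projective variety, possibly disconnected. For $y=gK_J$ write $\mf q_y=g\mf q$ and $\mf u_y=g\mf u$. Consider
\[
Z=\{(y,\xi)\in Y\times\mf p_\C:\xi\in\mf q_y\}=\mathbf K\times_{\mathbf Q}(\mf q\cap\mf p_\C).
\]
This is a smooth closed subvariety of $Y\times\mf p_\C$. The invariant form identifies $T_y^*Y$ with $\mf u_y\cap\mf k_\C$, and the conormal space of $Z$ at $(y,\xi)$ with $\mf u_y\cap\mf p_\C$.

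Let $\mathbf Q$ act through $\mathbf K_J$ on the space $V$ of Lemma~\ref{lem-split}, and let $\cV$ be the associated equivariant vector bundle on $Z$. The projection $\mf q\cap\mf p_\C\to\mf p_{J,\C}$ along $\mf u\cap\mf p_\C$ is $\mathbf Q$-equivariant. Composing it with $a$ gives an equivariant endomorphism of $\cV$, again denoted by $a$.

View $\cV$ as a coherent sheaf on $Y\times\mf p_\C$, and take its derived direct image on $\mf p_\C$. This is a complex of $\mathbf K$-equivariant $\C[\mf p]$-modules with bounded, finitely generated cohomology. Since $\mathbf K$ is reductive, the modules $\C[\mf p]\otimes E$, with $E$ a finite-dimensional representation, are projective among equivariant modules. By the syzygy theorem, the direct image is represented by a bounded complex $C$ in which each $C^j$ is a direct summand of such a module $\C[\mf p]\otimes E_j$. The endomorphism $a$ is then represented by an equivariant chain map.

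Extend this chain map by zero on complements of the $C^j$. We obtain equivariant polynomial maps $a_j\colon\mf p_\C\to\End(E_j)$, and we define
\[
F(k,\xi)=\sum_j(-1)^j\tr\big(k\,a_j(\xi)\,;E_j\big).
\]
Clearly $F\in\cA$. If $k$ fixes $\xi$, then $F(k,\xi)$ is the alternating trace of $ka$ on the fiber of $C$ at $\xi$. By base change,
\begin{equation}\label{eq-basechange}
F(k,\xi)=\str\big(ka\,;R\Gamma(Y,\cV_\xi)\big),
\end{equation}
where $\cV_\xi$ is the derived restriction of $\cV$ to $Y\times\{\xi\}$. The cohomology of $\cV_\xi$ is supported on $\{y:\xi\in\mf q_y\}$.

\subsubsection{Evaluation of $F$}

Let $\mf h_1$ be a $\theta$-stable Cartan subalgebra with $\dim\mf a_1\geq\dim\mf a$. By density, it suffices to check \eqref{eq-goal} at the points $(t,\xi)\in T_1\times\mf a_1$ such that $t$ has finite order, $t^\alpha\neq1$ for all nonreal roots, and $\alpha(\xi)\neq0$ for all real roots. The common centralizer of $t$ and $\xi$ in $\mf g$ is then $\mf h_1$.

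Suppose that $y=gK_J$, with $g\in K$, is fixed by $t$ and satisfies $\xi\in\mf q_y$. Then $g^{-1}tg\in K_J$. As $\xi$ is real and $\mf q\cap\overline{\mf q}=\mf j_\C$, we also have $g^{-1}\xi\in\mf p_J$. So $g\mf t$ centralizes $t$ and $\xi$, whence $g\mf t\subset\mf t_1$. Since $\dim\mf t_1\le\dim\mf t$, this is an equality, and $g^{-1}\mf a_1$ is maximal abelian in $\mf p_J$. After changing $g$ within $gK_J$, we get $g\mf h=\mf h_1$.

If $\mf h_1$ is not conjugate to $\mf h$, there is thus no such point $y$. Lemma~\ref{lem-lefschetz} and \eqref{eq-basechange} give $F(t,\xi)=0$.

If $\mf h_1=\mf h$, the points in question are exactly the $y=wK_J$ with $w\in\mathsf N/\mathsf N_J$. At each of them $t$ fixes no nonzero vector in $\mf u_y$, so Lemma~\ref{lem-lefschetz} applies. The Koszul resolution of $\cO_Z$ shows that the cohomology of $\cV_\xi\otimes^{\mathbf L}\C_y$ in degree $-j$ is $\cV_{(y,\xi)}\otimes\Lambda^j(\mf u_y\cap\mf p_\C)$, with $a$ acting on the first factor. The trace of $ta$ on the fiber $\cV_{(y,\xi)}$ is $\psi_0(w^{-1}tw,w^{-1}\xi)$. Using \eqref{eq-ratio}, \eqref{eq-psi0} and the $\mathsf N$-invariance of $\psi$, we find
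\[
F(t,\xi)=\sum_{w\in\mathsf N/\mathsf N_J}\Big(\frac{\enc}{\ec}\,\psi_0\Big)(w^{-1}tw,w^{-1}\xi)=\psi(t,\xi).
\]
This proves \eqref{eq-goal}, and with it Proposition~\ref{prop-extension}.\qed

\section{The Mackey analogy for traces}\label{sec-mackey}

\subsection{The stratified comparison}

For a class function $\phi\in\cO(K_L)$ and $\tau\in\Pi(L)$, set $\Xi_L(\phi)(\tau)=\tr\tau(\phi)$. We use the same notation when $\phi$ depends on a parameter $\nu$. The next result is the counterpart for traces of the triangularity argument in \cite[\S\,2.4]{AC}.

\begin{proposition}\label{prop-mackey}
\begin{enumerate}[(a)]
\item The map $\Xi_L$ is an isomorphism from the class functions in $\cO(K_L)$ onto $C(L)$.
\item The function $\Xi_L(\phi)$ is cuspidal if and only if $\phi$ vanishes on $K_{L'}$ for every $L'\subsetneq L$.
\item The maps $\Xi_L$ induce an isomorphism of graded spaces $\Xi\colon\cP^0\to\cP$.
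\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop-tempiric} to $M_L$, and let $\tau(\mu)$ be the tempiric representation with lowest $K_L$-type $\mu$. Filter the class functions by the spans of the conjugate characters $\overline{\chi}_\mu$ with $\mu$ of height at most $R$. Filter $C(L)$ by the functions supported on the corresponding $\tau(\mu)$. Both filtrations are exhaustive, with finite-dimensional steps.

The number $\Xi_L(\overline{\chi}_\mu)(\tau(\mu'))$ is the multiplicity of $\mu$ in $\tau(\mu')$. It is $1$ if $\mu'=\mu$, and otherwise it vanishes unless $\mu'$ has smaller height than $\mu$. So $\Xi_L$ respects the filtrations, and on each subquotient it is the bijection of bases $\mu\mapsto\tau(\mu)$. This proves (a).

Frobenius reciprocity gives
\[
\Xi_L(\phi)(i_{L'}^L\tau')=\Xi_{L'}(\phi|_{K_{L'}})(\tau').
\]
With the injectivity of $\Xi_{L'}$, this proves (b). It also shows that the restriction condition in the definition of $\cP^0$ is equivalent to \eqref{eq-C2}. As the maps $\Xi_L$ commute with $K$-conjugation, (c) follows.
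\end{proof}

\subsection{Distributions supported on $K$}

Let $\cR$ be the span of the distributions $u*\phi$ on $G$, where $u\in U(\mf g_\C)$ and where $\phi\in\cO(K)$ is viewed as a measure on $K$. Every $D\in\cR$ satisfies $D=e_\Gamma*D*e_\Gamma$ for some finite set $\Gamma$, so it acts with finite rank on admissible modules. Put
\[
\Theta(D)_L(\tau,\nu)=\tr\pi_{L,\tau,\nu}(D).
\]
For $F=\sum_j\phi_j\otimes p_j$ in $\cO(K)\otimes S(\mf p_\C)$, put $D_F=\sum_j\operatorname{sym}(p_j)*\phi_j\in\cR$, where $\operatorname{sym}$ is the symmetrization map. The next lemma takes the place of the spectral property of the Mackey embedding.

\begin{lemma}\label{lem-leading}
For every $D\in\cR$ we have $\Theta(D)\in\cP$. If $F\in\cA$ is homogeneous of degree $m$ in $\xi$, then $\Theta(D_F)-\Xi((F_L))$ has degree less than $m$.
\end{lemma}

\begin{proof}
Realize $\pi_\nu=\pi_{L,\tau,\nu}$ on the $K$-finite functions $h$ on $K$, with values in the space of $\tau$, such that $h(lk)=\tau(l)h(k)$ for $l\in K_L$. The action of $K$ does not depend on $\nu$. For $X\in\mf p$, decomposing $kX$ along $\mf n+\mf a_L+\mf m_L+\mf k$ gives
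\[
(\pi_\nu(X)h)(k)=(\pi_0(X)h)(k)+\langle k^{-1}\nu,X\rangle\,h(k).
\]
So $\Theta(D)_L$ is polynomial in $\nu$. It has finite support in $\tau$ by Frobenius reciprocity and Proposition~\ref{prop-tempiric}. The relations \eqref{eq-C1} and \eqref{eq-C2} hold for imaginary $\nu$, hence for all $\nu$. Thus $\Theta(D)\in\cP$.

The same formula shows that $\pi_\nu(D_F)$ has degree at most $m$ in $\nu$. Its part of degree $m$ is the operator by which $F$ acts in the representation $\varrho_{L,\tau,\nu}$ of $G_0$ attached to $\tau|_{K_L}$, namely
\[
(\varrho_{L,\tau,\nu}(F)h)(k)=\int_KF(x,k^{-1}\nu)\,h(kx)\,dx .
\]
This operator involves only finitely many $K_L$-types of $\tau$, and it has the kernel
\[
(k,k')\longmapsto\int_{K_L}F(k^{-1}lk',k^{-1}\nu)\,\tau(l)\,dl .
\]
Integrating over the diagonal and using the invariance of $F$, we get
\begin{equation}\label{eq-trace-motion}
\tr\varrho_{L,\tau,\nu}(F)=\tr\int_{K_L}F(l,\nu)\,\tau(l)\,dl=\Xi_L(F_L)(\tau,\nu).
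\end{equation}
This proves the second assertion.
\end{proof}

\begin{theorem}\label{th-algebraic}
The map $\Theta\colon\cR\to\cP$ is surjective.
\end{theorem}

\begin{proof}
Let $\varphi\in\cP$ be nonzero. Up to conjugacy it consists of finitely many nonzero polynomials; let $m$ be their largest degree. By Proposition~\ref{prop-mackey} and Theorem~\ref{th-motion}, the part of degree $m$ of $\varphi$ is $\Xi((F_L))$ for some $F\in\cA$, which we may take homogeneous of degree $m$. By Lemma~\ref{lem-leading}, $\varphi-\Theta(D_F)$ is an element of $\cP$ of smaller degree. We conclude by induction on $m$.
\end{proof}

\begin{corollary}\label{cor-cuspidal}
Let $q\in C_{\mathrm{cusp}}(L)\otimes\C[\mf a_L]$ be $W_L$-invariant. There exists $D\in\cR$ such that $\Theta(D)_L=q$, and $\Theta(D)_{L'}=0$ for every $L'$ with $d(L')\geq d(L)$ that is not conjugate to $L$.
\end{corollary}

\begin{proof}
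By Proposition~\ref{prop-mackey}, the function $\psi=\Xi_L^{-1}(q)$ satisfies the hypotheses of Proposition~\ref{prop-extension}. Take the resulting $F$, and apply Theorem~\ref{th-algebraic} to $\Xi((F_{L'})_{L'})$.
\end{proof}

\section{From polynomials to Paley--Wiener functions}\label{sec-pw}

Fix a minimal Levi subgroup $L_0$ and a Cartan subalgebra $\mf t_0$ of $\mf m_{L_0}$. The space $\mf s=i\mf t_0\oplus\mf a_{L_0}$ is Euclidean, and the Weyl group $W$ of $(\mf g_\C,\mf s_\C)$ acts on it. Choose a set $\mathcal L$ of representatives for the conjugacy classes of Levi subgroups, all containing $L_0$.

For $L\in\mathcal L$, let $\mf s^L$ be the orthogonal complement of $\mf a_L$ in $\mf s$. The infinitesimal character of $\tau\in\Pi(L)$ is represented by some $\lambda_\tau\in\mf s^L$, and that of $\pi_{L,\tau,\nu}$ by $\lambda_\tau+\nu$. For a $W$-invariant function $U$ on $\mf s_\C$, we write $U(\pi)$ for its value at the infinitesimal character of $\pi$.

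\subsection{Multipliers}

We use Arthur's operator-valued Paley--Wiener theorem, which holds in Harish-Chandra's class \cite[Theorem~III.4.1]{Art83}; see also \cite{BS}. Let $I_\sigma$ be the space of $K$-finite vectors in the compact picture of $\pi_{L_0,\sigma,\nu}$.

\begin{theorem}[Arthur]\label{th-arthur}
The map $f\mapsto(\pi_{L_0,\sigma,\nu}(f))$ is a topological isomorphism from $\cH_r(G)_\Gamma$ onto the space of families $\Psi(\sigma,\nu)\in\End(I_\sigma)$ such that:
\begin{enumerate}[(i)]
\item $\Psi=e_\Gamma\Psi e_\Gamma$, and the matrix entries of $\Psi$ lie in $\PW_r(\mf a_{L_0})$;
\item $\Psi$ satisfies every linear relation, among finitely many values of $\nu$-derivatives of matrix entries, that is satisfied by the family $\pi_{L_0,\sigma,\nu}(x)$ for all $x\in G$.
\end{enumerate}
\end{theorem}

The following is a variant of Arthur's multiplier theorem, with the same proof.

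\begin{lemma}\label{lem-multiplier}
Let $D=e_\Gamma*D*e_\Gamma\in\cR$. There is a continuous linear map $U\mapsto f_{U,D}$ from $\PW_r(\mf s)^W$ to $\cH_r(G)_\Gamma$ such that, for all $L$, $\tau$ and $\nu$,
\[
\tr\pi_{L,\tau,\nu}(f_{U,D})=U(\pi_{L,\tau,\nu})\,\Theta(D)_L(\tau,\nu).
\]
\end{lemma}

\begin{proof}
Put $\Psi(\sigma,\nu)=U(\lambda_\sigma+\nu)\,\pi_{L_0,\sigma,\nu}(D)$. This family satisfies (i), and depends continuously on $U$. If $U$ is replaced by a $W$-invariant polynomial, then $\Psi$ is the transform of a compactly supported distribution $z*D$, with $z$ central in $U(\mf g_\C)$, and so it satisfies (ii). Since $U$ is the locally uniform limit of its Taylor polynomials, which are $W$-invariant, (ii) holds for $U$ as well.

Let $f_{U,D}$ be the function given by Theorem~\ref{th-arthur}. By the subquotient theorem, $\pi(f_{U,D})=U(\pi)\pi(D)$ for every irreducible admissible $\pi$. All composition factors of $\pi_{L,\tau,\nu}$ have the same infinitesimal character, and the formula follows.
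\end{proof}

\subsection{Extension and division}

The next lemma combines results of Cowling \cite{Cow} and Ra\"is \cite{Rai}. We recall the constructions in order to have continuity. Fix a basis $(h_j)$ of $\C[\mf s]$ as a module over $\C[\mf s]^W$.

\begin{lemma}\label{lem-division}
Let $L\in\mathcal L$ and $\lambda\in\mf s^L$. There are continuous linear maps $u\mapsto U_j$ from $\PW_r(\mf a_L)$ to $\PW_r(\mf s)^W$ such that
\[
u(\nu)=\sum\nolimits_jU_j(\lambda+\nu)\,h_j(\lambda+\nu)\qquad(\nu\in\mf a_{L,\C}).
\]
\end{lemma}

\begin{proof}
Write $u(\nu)=\int g(X)e^{\langle\nu,X\rangle}dX$, with $g$ smooth and supported in $\|X\|\le r$. Let $b$ be a smooth function on $\mf s^L$, supported in the unit ball and of integral one. For $X\in\mf a_L$ with $\|X\|<r$, and $X'\in\mf s^L$, put $\varepsilon=(r^2-\|X\|^2)^{1/2}$ and
\[
\widetilde g(X+X')=g(X)\,\varepsilon^{-\dim\mf s^L}\,b(X'/\varepsilon)\,e^{-\langle\lambda,X'\rangle}.
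\]
Set $\widetilde g=0$ elsewhere. Since $g$ vanishes to infinite order on $\|X\|=r$, the function $\widetilde g$ is smooth and depends continuously on $g$. It is supported in the ball of radius $r$. Its transform $\widetilde u\in\PW_r(\mf s)$ satisfies $\widetilde u(\lambda+\nu)=u(\nu)$.

Let $\varpi$ be the product of the positive roots, and put $\partial v=\varpi^{-1}\sum_{w\in W}\det(w)\,v\circ w$. The pairing $\partial(hh')$ on $\C[\mf s]$ is perfect over $\C[\mf s]^W$ \cite{Dem}. Let $(h'_j)$ be the basis dual to $(h_j)$. Then $v=\sum_jh_j\,\partial(h'_jv)$ for every polynomial $v$, and hence for every entire function. By Cauchy's estimates, exact division by a linear form preserves $\PW_r$ and is continuous. So we may take $U_j=\partial(h_j'\widetilde u)$.
\end{proof}

\subsection{Proof of the trace Paley--Wiener theorem}

Let $\Sigma=(\Sigma_L)_{L\in\mathcal L}$ be a collection of finite sets $\Sigma_L\subset\Pi(L)$. Let $\cP_r(\Sigma,d)$ be the space of those $\varphi\in\cP_r$ such that $\varphi_L$ is supported in $\Sigma_L$ for all $L\in\mathcal L$, and vanishes when $d(L)>d$. The space $\cI_r(G)_\Gamma$ embeds into $\cP_r(\Sigma,d(L_0))$ for some $\Sigma$ that depends only on $\Gamma$. By Lemma~\ref{lem-tempered}, Theorem~\ref{th-main} therefore follows from the next statement.

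\begin{proposition}
For every $\Sigma$ and $d$ there is a finite set $\Gamma'\subset\Khat$ and, for each $r>0$, a continuous linear map $\varphi\mapsto f_\varphi$ from $\cP_r(\Sigma,d)$ to $\cH_r(G)_{\Gamma'}$, such that $\tr\pi_{L,\tau,\nu}(f_\varphi)=\varphi_L(\tau,\nu)$ for all $L$, $\tau$ and $\nu$.
\end{proposition}

\begin{proof}
We argue by induction on $d$; the space is zero for $d<0$. Let $\varphi\in\cP_r(\Sigma,d)$, and let $L\in\mathcal L$ satisfy $d(L)=d$. By \eqref{eq-C1} and \eqref{eq-C2}, $\varphi_L$ is a $W_L$-invariant element of $C_{\mathrm{cusp}}(L)\otimes\PW_r(\mf a_L)$.

All constituents of a representation $i_{L'}^L\tau'$ have the same infinitesimal character. So the space of cuspidal functions supported in $\Sigma_L$ has a finite basis $(c_i)$ in which each $c_i$ is supported on representations with a single infinitesimal character $\lambda_i$. Write $\varphi_L=\sum_ic_i\otimes u_i$, and apply Lemma~\ref{lem-division} to $u_i$ and $\lambda_i$. We obtain elements $U_{ij}\in\PW_r(\mf s)^W$, linear and continuous in $\varphi$, such that
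\[
\varphi_L(\tau,\nu)=\sum_{i,j}U_{ij}(\pi_{L,\tau,\nu})\,c_i(\tau)\,h_j(\lambda_i+\nu).
\]
Both $\varphi_L$ and the factors $U_{ij}(\pi_{L,\tau,\nu})$ are $W_L$-invariant. We may therefore replace $c_i(\tau)h_j(\lambda_i+\nu)$ by its average $q_{ij}$ over $W_L$. This is an invariant element of $C_{\mathrm{cusp}}(L)\otimes\C[\mf a_L]$, and it depends neither on $\varphi$ nor on $r$.

Let $D_{ij}\in\cR$ be attached to $q_{ij}$ by Corollary~\ref{cor-cuspidal}. Let $f$ be the sum of the functions $f_{U_{ij},D_{ij}}$ of Lemma~\ref{lem-multiplier}, over all $i$ and $j$ and all $L\in\mathcal L$ with $d(L)=d$. Then $f\in\cH_r(G)$ is linear and continuous in $\varphi$, and its traces agree with $\varphi$ on every Levi subgroup $L$ with $d(L)\geq d$.

The difference between $\varphi$ and the traces of $f$ thus lies in $\cP_r(\Sigma',d-1)$, where $\Sigma'$ is the union of $\Sigma$ and the supports of the finitely many families $\Theta(D_{ij})$. Neither $\Sigma'$ nor the $K$-types of the $D_{ij}$ depend on $\varphi$ or $r$. The induction hypothesis, applied to this difference, completes the proof.
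\end{proof}

\subsection{Covering groups and further remarks}

Let $\widetilde G$ be a central extension, by the group $\boldsymbol\mu_m$ of $m$-th roots of unity, of the real points of a connected reductive algebraic group. A representation is \emph{genuine} if each $\epsilon\in\boldsymbol\mu_m$ acts by the scalar $\epsilon$. A function is \emph{anti-genuine} if $f(\epsilon x)=\epsilon^{-1}f(x)$.

\begin{corollary}\label{cor-covers}
For every $r>0$, the trace map sends the anti-genuine functions in $\cH_r(\widetilde G)$ onto the elements of $\cI_r(\widetilde G)$ supported on genuine representations. It is continuous and open for the inductive limit topologies. In particular, the hypothesis of \cite[\S\,3.3]{Li14} always holds, and the invariant trace formula of \cite{Li14} is valid for every adelic cover considered there.
\end{corollary}

\begin{proof}
The group $\widetilde G$ is in Harish-Chandra's class. Take $f_\varphi$ from Theorem~\ref{th-main} and project it onto its anti-genuine component. This preserves the support condition and the traces in genuine representations, and it kills the other traces. Openness follows from the existence of a continuous right inverse on each step of the inductive limit. The same argument applies to the preimage in $\widetilde G$ of every Levi subgroup.
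\end{proof}

\begin{remark}
The proof uses only that $\varphi$ defines an element of $\cP_r$. So it applies equally when the Paley--Wiener space is described by means of Arthur's virtual characters, induced from elliptic ones. Indeed each family $\pi_{L,\tau,\nu}$ is a finite linear combination of families of such characters, with coefficients independent of $\nu$. By restriction of scalars, Corollary~\ref{cor-covers} also treats all the archimedean places of a number field at once.
\end{remark}

\begin{remark}
The radius in Theorem~\ref{th-main} is optimal, since $\cH_r(G)$ maps into $\cI_r(G)$. We have not tried to optimize the set $\Gamma'$, and the argument does not show that its elements can be taken of height at most the largest height in $\Gamma$.
\end{remark}

\end{document}
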